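\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=red]{hyperref}
\setlist[enumerate]{label={(\roman*)}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CS}{\mathcal{S}}
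\newcommand{\CV}{\mathcal{V}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pt}{\mathsf{p}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\baselineskip=16pt
\parskip=5pt

\title[Stable pairs of all ranks]{Rationality and symmetry for stable pairs of all ranks via the twist along the structure sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sum the degree zero stable pair invariants of a simply connected Calabi--Yau 3-fold over all ranks and all Euler characteristics, keeping $\ch_1$ and $\ch_2$ fixed. We prove that the sum is a rational function of two variables and satisfies a functional equation. For $c_1=0$ and fixed $c_2$, the Donaldson--Thomas invariants of all ranks are therefore governed by finitely many numbers, through a two-variable form of the Gopakumar--Vafa formula. For sheaves of minimal positive degree we obtain linear relations between the invariants of different ranks.

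The symmetry is a birational involution which interpolates between the derived dual and its composition with the spherical twist along $\CO_X$. The proof combines wall-crossing with a boundedness theorem in which the rank is not fixed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}\label{subsec: overview}

Let $X$ be a Calabi--Yau 3-fold. In each curve class, the generating series of Pandharipande--Thomas invariants~\cite{PT09} is a rational function of $q$, invariant under $q\leftrightarrow q^{-1}$~\cite{Br11,To10}. When $X$ contains a suitable ruled divisor, Buelles and Moreira~\cite{BM21} add a second variable which records the class of the ruling. They prove rationality in both variables, and a functional equation which comes from a spherical twist composed with the derived dual.

Every Calabi--Yau 3-fold has a spherical twist, the one along $\CO_X$. The variable attached to it records the \emph{rank}. We show that rationality and a functional equation hold for this variable on every simply connected $X$.

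Fix an ample class $H$. Let $N(X)$ be the numerical Grothendieck group and $\pt$ the class of a point. For $\alpha\in N(X)$ put
\[ r(\alpha)=\ch_0(\alpha),\quad c(\alpha)=H^2\cdot\ch_1(\alpha),\quad d(\alpha)=-H\cdot\ch_2(\alpha),\quad n(\alpha)=-\chi(\alpha). \]
We call $c(\alpha)$ the degree. Let $\Gamma\subset N(X)$ be the subgroup where $r=c=n=0$. A class of degree zero is uniquely of the form
\[ (r,\gamma,n)=r[\CO_X]+\gamma-n\pt,\qquad \gamma\in\Gamma, \]
and $\gamma$ amounts to the pair $(\ch_1,\ch_2)$. Its derived dual $\gamma^\vee$ is obtained by changing the sign of $\ch_1$. If $\ch_1=0$, we identify $\gamma$ with the curve class $\beta=-\ch_2$. This is always the case in Picard rank one.

We use the higher rank stable pairs of Lo and Toda~\cite{Lo12,To20}. A \emph{pair} is a complex $P\in D^b(X)$ with cohomology in degrees $0$ and $1$, such that
\begin{enumerate}
\item $\CH^0(P)$ is torsion-free and slope semistable of degree zero,
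\item $\CH^1(P)$ is $0$-dimensional,
\item $\Hom(\CO_p[-1],P)=0$ for all points $p\in X$.
\end{enumerate}
We call $P$ \emph{non-degenerate} if $\Hom(\CO_X,P)=0$. Examples are the non-trivial stable bundles of degree zero, and the complexes $U\otimes\CO_X\to F$, where $F$ is pure of dimension one and $U\subset H^0(F)$ generates $F$ outside a finite set.

Let $\PT_{r,\gamma,n}\in\BQ$ be the generalized Donaldson--Thomas invariant of the category of non-degenerate pairs (Definition~\ref{def: PT}). For $r=1$ and $\gamma=\beta\neq0$ it is the usual stable pair invariant. Define
\[ \PT_\gamma(q,x)=\sum_{r\geq1}\sum_{n\in\BZ}(-1)^{rn}\,\PT_{r,\gamma,n}\,q^n x^r, \]
and introduce the coordinates
\[ u=q(1-x),\qquad v=q^{-1},\qquad\text{so that}\quad x=1-uv. \]

\begin{theorem}\label{thm: main}
Let $X$ be a simply connected Calabi--Yau 3-fold and $\gamma\in\Gamma$. Then $\PT_\gamma(q,x)$ is the Laurent expansion at $q=0$ of a rational function
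\[ f_\gamma(q,x)\in\BQ\Big[u,\,v,\,\frac1{1-u^k},\,\frac1{1-v^k}\ \Big|\ k\geq1\Big], \]
and
\[ f_\gamma\Big(\frac{1}{q(1-x)},\,x\Big)=f_{\gamma^\vee}(q,x). \]
In particular, for a curve class $\beta$ the function $f_\beta$ is symmetric in $u$ and $v$.
\end{theorem}

The coefficient of $x$ recovers the rank one theorem. The shape of the denominator implies a vanishing which is uniform in the rank: there is a constant $B_\gamma$ such that $\PT_{r,\gamma,n}=0$ for $n<r-B_\gamma$. A version of the theorem for finite fundamental group is given in Section~\ref{subsec: pi1}.

\subsection{Gopakumar--Vafa form}\label{subsec: GV}

The poles of $f_\gamma$ can be split off exactly. Let $\mathfrak g$ be the vector space with basis $z^\alpha$, $\alpha\in N(X)$, and with product and Poisson bracket
\[ z^\alpha z^{\alpha'}=(-1)^{\chi(\alpha,\alpha')}z^{\alpha+\alpha'},\qquad \{z^\alpha,z^{\alpha'}\}=\chi(\alpha',\alpha)\,z^\alpha z^{\alpha'}. \]
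Set $x=z^{[\CO_X]}$, $q=z^{-\pt}$ and $t^\gamma=z^\gamma$. Then $z^{(r,\gamma,n)}=(-1)^{rn}x^rq^nt^\gamma$. The $t^\gamma$ Poisson commute with $x$ and $q$, and
\[ \{x,q\}=xq,\qquad \{u,v\}=1-uv. \]
Products $e^Ae^B$ will always be formed with the Baker--Campbell--Hausdorff formula for this bracket.

Let $N_{n,\beta}$ be the Joyce--Song invariant~\cite{JS12} of semistable $1$-dimensional sheaves of class $\beta$ and Euler characteristic $n$. It is even in $n$ and periodic with period $H\cdot\beta$. Put
\[ R(w)=\sum_{\beta>0}\Big(\tfrac12N_{0,\beta}+\sum_{n>0}N_{n,\beta}\,w^n\Big)t^\beta,\qquad \PT=\sum_{\gamma}\PT_\gamma(q,x)\,t^\gamma. \]
The coefficient of $t^\beta$ in $R(w)$ is a rational function with denominator $1-w^{H\cdot\beta}$, and $R(w^{-1})=-R(w)$.

\begin{theorem}\label{thm: GV}
Let $X$ be a simply connected Calabi--Yau 3-fold. There are unique \emph{polynomials} $C_\gamma\in(1-uv)\,\BQ[u,v]$, indexed by the $\gamma$ with $d(\gamma)>0$, of which finitely many are non-zero for each value of $d(\gamma)$, such that
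\[ e^{\PT}=e^{R(u)}\,e^{C}\,e^{R(v)},\qquad C=\sum_\gamma C_\gamma(u,v)\,t^\gamma. \]
They satisfy $C_\gamma(v,u)=C_{\gamma^\vee}(u,v)$.
\end{theorem}

For a curve class we can therefore write
\[ C_\beta=\sum_{r\geq1}\sum_{g\geq1}n_{r,g,\beta}\,(1-uv)^r\big((1-u)(1-v)\big)^{g-1}, \]
and \emph{only finitely many of the numbers $n_{r,g,\beta}\in\BQ$ are non-zero}.

Suppose for instance that $\mathrm{Pic}(X)=\BZ H$ and $H\cdot\beta=1$. No brackets contribute, $N_{n,\beta}$ is a constant $n_{0,\beta}$, and
\[ f_\beta=n_{0,\beta}\,\frac{1-uv}{(1-u)(1-v)}+\sum_{r,g\geq1}n_{r,g,\beta}\,(1-uv)^r\big((1-u)(1-v)\big)^{g-1}. \]
To first order in $x$ this is the BPS expansion of~\cite{PT10}, and the $n_{1,g,\beta}$ are the Gopakumar--Vafa invariants. The first fraction equals $\sum_{n>0}q^n\big((1-x)^n-1\big)$. It is the generating series of the signed Euler characteristics of the Grassmannians $\mathrm{Gr}\big(r,H^0(\CO_{\mathbb P^1}(n-1))\big)$.

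\subsection{Donaldson--Thomas invariants}

Let $\DT_\alpha\in\BQ$ be the invariant of Gieseker semistable sheaves of class $\alpha$~\cite{JS12,Th00}. For a reduced Hilbert polynomial $p$, let $\DT(p)$ be the sum of the terms $\DT_\alpha z^\alpha$ with this polynomial. Let $M(q)=\prod_{k\geq1}(1-q^k)^{-k}$.

\begin{corollary}\label{cor: DT}
Let $X$ be a simply connected Calabi--Yau 3-fold. Then
\[ \prod_p e^{\DT(p)}=\Big(e^{\Li_2(x)}\,e^{R(u)}\,e^{C}\,e^{R(v)}\Big)\Big|_{x\mapsto xM(q)^{e(X)}}, \]
where $p$ runs in decreasing order through the reduced Hilbert polynomials of torsion-free sheaves of degree zero. For each $d_0$, the invariants $\DT_\alpha$ with
\[ r(\alpha)>0,\qquad c(\alpha)=0,\qquad d(\alpha)\leq d_0 \]
are thus determined by finitely many of them, together with $e(X)$ and finitely many $N_{n,\beta}$.
\end{corollary}

In the smallest positive degree the same mechanism gives linear relations. No strictly semistable sheaves occur there, so the relations involve only the integer invariants of Thomas.

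\begin{theorem}\label{thm: sum}
Let $X$ be a simply connected Calabi--Yau 3-fold, and let $D$ be a divisor class for which $H^2\cdot D$ is positive and minimal. Let $\alpha$ be a class with
\[ r(\alpha)=0,\qquad\ch_1(\alpha)=D,\qquad d(\alpha)>\tfrac12H\cdot D^2,\qquad \chi=\chi(\alpha)>0. \]
Then $\DT_{\alpha+r[\CO_X]}=0$ for $r\gg0$, and
\[ \sum_{r\geq0}(-1)^{r\chi}\,r^k\,\DT_{\alpha+r[\CO_X]}=0\qquad\text{for }0\leq k<\chi. \]
\end{theorem}

The term $r=0$ counts sheaves on surfaces, and the term $r=1$ counts curves.

\subsection{Spherical twist}

The Seidel--Thomas twist~\cite{ST01} is defined by the triangle
\[ R\Hom(\CO_X,E)\otimes\CO_X\to E\to\ST(E). \]
On $N(X)$, the derived dual and its composition with $\ST$ are involutions which generate an infinite dihedral group. Both fix $x$. They act on $q$ by
\[ q\mapsto\frac1q\qquad\text{and}\qquad q\mapsto-\frac1{qx}. \]
These are the leading terms at $x=0$ and at $x=\infty$ of the involution in Theorem~\ref{thm: main}. Order by order in $x$, the functional equation only expresses derived duality. The twist is seen at $x=\infty$, and it is the rationality in $x$ which allows us to go there.

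\subsection{Outline}

Section~\ref{sec: heart} introduces an abelian category $\CA$ which contains all pairs and in which $\CO_X$ is simple. Section~\ref{sec: Hall} relates pairs, by Hall algebra identities, to self-dual subcategories $\CL_m\subset\CA$. For large $m$ the trivial subobjects can be split off inside $\CL_m$.

The main step is Theorem~\ref{thm: bounded}: once $d$ is bounded, the non-degenerate objects of $\CL_m$ \emph{of all ranks} form a bounded family. Their generating series is therefore a Laurent polynomial. In Section~\ref{sec: rationality} we use duality to show that it is a polynomial in $u$ and $v$, and we deduce Theorems~\ref{thm: main} and~\ref{thm: GV}. Theorem~\ref{thm: sum} is proved in Section~\ref{sec: minimal}. The boundedness uses an estimate for sections of stable reflexive sheaves, which is proved analytically in Appendix~\ref{appendix}.

\subsection{Related work}

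Toda~\cite{To16} asked what constraints the autoequivalences of $D^b(X)$ impose on stable pair invariants. Answers are known when $X$ contains a plane~\cite{To16}, is elliptically fibered~\cite{OS20}, or contains a ruled divisor~\cite{BCR22,BM21}. Our results concern the twist along $\CO_X$ and need no special geometry. The idea of composing a spherical twist with the dual is taken from~\cite{BM21}.

Toda~\cite{To20} proved the DT/PT correspondence and rationality in $q$ for one rank at a time, assuming that rank and degree are coprime; see also~\cite{GK17}. The category $\CA$ and the first two identities of Proposition~\ref{prop: identities} follow his paper. Complexes $U\otimes\CO_X\to F$ were counted in~\cite{CDP10,St12}. For a smooth curve they are related to Pellikaan's two-variable zeta function~\cite{Pe96}, whose functional equation has the same shape as ours.

The substitution $q\mapsto q(1-x)$ is the cluster transformation which Kontsevich and Soibelman attach to a spherical object~\cite{KS08}. Our polynomiality is an analog, for compact 3-folds, of the Laurent phenomenon for quivers with potential~\cite{Na13}. Reflections of sheaves of minimal degree were studied by Markman and Yoshioka on K3 surfaces~\cite{Ma01,Yo99}, and by Nakashima in higher dimension~\cite{Nak02}. Improvements of Bogomolov's inequality in large rank were proposed in~\cite{DRY06,FLZ22}. We need only a qualitative statement of this kind, and its proof uses a method of Rumin and Frank~\cite{Fr14,Ru10}.

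Our results have the following limits. The relations involve higher ranks. By Feyzbakhsh--Thomas~\cite{FT23} and Rekuski~\cite{Re26} they can be rewritten in terms of rank one invariants, but we do not obtain a closed functional equation in rank one alone. The bounds are not effective. We do not prove any integrality property of the numbers $n_{r,g,\beta}$.

\subsection{Conventions}

All varieties are complex and projective. A Calabi--Yau 3-fold is smooth with $K_X\cong\CO_X$ and $H^1(\CO_X)=0$. Outside Section~\ref{subsec: pi1}, $X$ is simply connected. Curve classes are numerical. The derived dual of a complex is $E^\vee$, and the ordinary dual of a sheaf is $E^*$.

\section{Tilted t-structure}\label{sec: heart}

\subsection{Bounded families}

For $F\in\Coh_{\leq1}(X)$ we call $H\cdot\ch_2(F)$ the multiplicity. The slope is $\nu(F)=\chi(F)/(H\cdot\ch_2(F))$, and it is $+\infty$ for $0$-dimensional sheaves. We write $\nu_{\max}$ and $\nu_{\min}$ for the extreme Harder--Narasimhan slopes, with $\nu_{\max}(0)=-\infty$ and $\nu_{\min}(0)=+\infty$.

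We use the following standard facts. The first is due to Maruyama, see~\cite[Theorem 4.4]{La04}. For the next two see~\cite[Section 3.3]{HL10}.
\begin{enumerate}[label={(B\arabic*)}]
\item\label{B1} Consider the torsion-free slope semistable sheaves of fixed rank and degree with $d\leq d_0$. Their Euler characteristic is bounded above. Those with $\chi$ bounded below form a bounded family, and so do the reflexive ones.
\item\label{B2} The sheaves in $\Coh_{\leq1}(X)$ with multiplicity and $\chi$ bounded above and $\nu_{\min}$ bounded below form a bounded family.
\item\label{B3} If the multiplicity and $\nu_{\max}$ of $F$ are bounded above, then so is $h^0(F)$.
\item\label{B4} There is $m(d_0)\geq0$ such that $H^1(F)=0$ whenever $F$ has multiplicity at most $d_0$ and $\nu_{\min}(F)>m(d_0)$.
\end{enumerate}
The last fact follows from \ref{B2} and Serre vanishing, because $\nu(F(1))=\nu(F)+1$.

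\subsection{The category \texorpdfstring{$\CA$}{A}}

Let $\Coh_{\geq2}(X)$ consist of the sheaves without non-zero subsheaves of dimension at most one, and consider the tilted heart
\[ \CB=\big\langle\Coh_{\geq2}(X),\,\Coh_{\leq1}(X)[-1]\big\rangle. \]
Let $\CS$ be the category of torsion-free slope semistable sheaves of degree zero, and put
\[ \CA=\{E\in\CB\mid\CH^0(E)\in\CS\}. \]
The functor $\CH^0\colon\CB\to\Coh(X)/\Coh_{\leq1}(X)$ is exact. In the target, the semistable objects of degree zero are closed under kernels, cokernels and extensions. Hence the same holds for $\CA\subset\CB$.

By the Bogomolov and Hodge index inequalities, $d$ takes values in $\frac12\BZ_{\geq0}$ on $\CA$. The objects of rank zero are the $F[-1]$ with $F\in\Coh_{\leq1}(X)$.

For such $F$ and for $G$ reflexive we have $\Ext^1(F,G)=0$. Thus, if $F[-1]$ is a subobject of $E\in\CA$, then $F$ is an extension of a subsheaf of $\CH^1(E)$ by a subsheaf of $\CH^0(E)^{**}/\CH^0(E)$. It follows that $E$ has a largest subobject of rank zero. We denote it by $T(E)[-1]$. The multiplicity of $T(E)$ is at most $d(E)$, and
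\[ \Hom(F[-1],E)=\Hom(F,T(E)),\qquad\Hom(E,F[-1])=\Hom(\CH^1(E),F). \]
Define
\[ \nu^+(E)=\nu_{\max}(T(E)),\qquad\nu^-(E)=\nu_{\min}(\CH^1(E)). \]
We will use the following extension-closed subcategories of $\CA$, where $m\geq0$ is real and $I\subset(-\infty,\infty]$ is an interval:
\begin{align*}
\CP&=\{E\mid\nu^+(E)<\infty,\ \nu^-(E)=\infty\},\\
\CL_m&=\{E\mid\nu^+(E)\leq m,\ \nu^-(E)\geq-m\},\\
\CC_I&=\{F[-1]\mid\text{all Harder--Narasimhan slopes of $F$ lie in }I\},\\
\CV&=\{\CO_X^{\oplus k}\mid k\geq0\}.
\end{align*}
Thus $\CP$ is the category of pairs. For any class of objects $\CZ$, we write $\CZ^\circ$ for the objects $E\in\CZ$ with $\Hom(\CO_X,E)=0$.

\begin{lemma}\label{lem: fixed rank}
For all $m$ and $k$, the objects $E\in\CA$ with $\nu^-(E)\geq-m$ and $r(E),d(E),n(E)\leq k$ form a bounded family.
\end{lemma}
\begin{proof}
We have $n(E)=-\chi(\CH^0(E))+\chi(\CH^1(E))$. Both terms are bounded below, the first by \ref{B1}. Hence both are bounded. By \ref{B1} and \ref{B2} the two cohomology sheaves vary in bounded families, and so does $E$.
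\end{proof}

\subsection{Duality}

\begin{lemma}\label{lem: dual}
If $E\in\CA$ and $\nu^+(E)<\infty$, then $E^\vee\in\CA$ and $\nu^+(E^\vee)=-\nu^-(E)$. In particular, the derived dual preserves $\CL_m$.
\end{lemma}
\begin{proof}
Dualize the triangle $\CH^0(E)\to E\to\CH^1(E)[-1]$. We see that $E^\vee$ has cohomology in degrees $0,1,2$, that $\CH^0(E^\vee)=\CH^0(E)^*$, and that the other two cohomology sheaves have dimension at most one. For a point $p$,
\[ \Hom(\CH^2(E^\vee),\CO_p)=\Hom(E^\vee,\CO_p[-2])=\Hom(\CO_p[-1],E)=0. \]
Hence $E^\vee\in\CA$. Likewise $\Hom(\CO_p[-1],E^\vee)=\Hom(E,\CO_p[-2])=0$.

If $F$ is semistable of finite slope, then $(F[-1])^\vee=F'[-1]$ with $F'$ semistable of the opposite slope. The formula for $\nu^+$ follows from $\Hom(F[-1],E^\vee)=\Hom(E,F'[-1])$.
\end{proof}

\subsection{Trivial subobjects}

The object $\CO_X\in\CA$ has no non-zero subobject or quotient of rank zero, so it is simple. For $E\in\CA$ we thus have an exact sequence
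\begin{equation}\label{eq: bar}
0\to\Hom(\CO_X,E)\otimes\CO_X\to E\to\overline E\to0
\end{equation}
in $\CA$. Since $\Ext^1(\CO_X,\CO_X)=0$, we have $\overline E\in\CA^\circ$. This is the only way to write $E$ as an extension of an object of $\CA^\circ$ by an object of $\CV$.

\begin{lemma}\label{lem: bar}
Let $E\in\CA$ with $d(E)\leq d_0$, and let $m\geq m(d_0)$. Then $\nu^-(E)=\nu^-(\overline E)$, and $\nu^+(E)\leq m$ if and only if $\nu^+(\overline E)\leq m$.
\end{lemma}
\begin{proof}
The first claim holds because $\CH^1(E)=\CH^1(\overline E)$. Let $F$ be semistable of slope greater than $m$ and multiplicity at most $d_0$. Then $\Ext^1(F,\CO_X)=0$, and $\Ext^2(F,\CO_X)=H^1(F)^*=0$ by \ref{B4}. So \eqref{eq: bar} gives $\Hom(F[-1],E)=\Hom(F[-1],\overline E)$. These $F$ suffice to test the condition $\nu^+\leq m$.
\end{proof}

\section{Hall algebra and wall-crossing}\label{sec: Hall}

\subsection{Integration map}

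Let $\CM$ be the stack of complexes without negative self-extensions~\cite{Li06}. The objects of $\CB$ form an open substack. Let $\mathrm H(\CB)$ be its motivic Hall algebra, in which the first factor of a product is the subobject. The regular elements form a subalgebra $\mathrm H^{\mathrm{reg}}$ which is commutative modulo $\BL-1$~\cite{Br12}. Hence
\[ \mathfrak h=(\BL-1)^{-1}\mathrm H^{\mathrm{reg}} \]
is a Lie algebra under the commutator. The integration map $I$ sends a variety over the component $\CM_\alpha$ to its Euler characteristic, weighted by the Behrend function of $\CM$, times $z^\alpha$. We put $J(\epsilon)=-I((\BL-1)\epsilon)$.

\begin{theorem}[Joyce, Joyce--Song, Bridgeland, Toda]\label{thm: integration}\hfill
\begin{enumerate}
\item The map $J\colon\mathfrak h\to\mathfrak g$ is a homomorphism of graded Lie algebras \cite[Theorem 2.8]{To20}.
\item Let $\delta$ be the stack of Gieseker semistable sheaves with a fixed reduced Hilbert polynomial, including the zero sheaf. Every homogeneous component of $\log\delta$ lies in $\mathfrak h$ \cite[Theorem 8.7]{Jo07}, and the coefficients of $J(\log\delta)$ are the Joyce--Song invariants~\cite{JS12}.
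\item The same holds for $\CV$, with $J(\log\delta)=\Li_2(x)=\sum_{k\geq1}x^k/k^2$. The invariant of $0$-dimensional sheaves of length $n$ is $-e(X)\sum_{k\mid n}k^{-2}$ \cite[Sections 6.1, 6.3]{JS12}.
\end{enumerate}
\end{theorem}

In (ii), sheaves of dimension at most one are placed in degree $1$. Our bracket on $\mathfrak g$ is the negative of the one in~\cite{To20}, which compensates for the sign in $J$.

\subsection{Completion}

Call a set of classes of objects of $\CA$ \emph{admissible} if for each $k$ it contains only finitely many classes with $r,d,n\leq k$. Formal sums with admissible support can be multiplied. A non-zero object with $r=d=0$ has $n>0$. Hence exponentials, logarithms and the Baker--Campbell--Hausdorff series converge on sums without constant term. We work with such sums from now on.

For a subcategory $\CZ$ let $\delta(\CZ)$ be the sum of the stacks of its objects. We use this for $\CS$, $\CV$, $\CP$, $\CP^\circ$, $\CL_m$, $\CL_m^\circ$, and for $\CC_I$ with $I$ bounded below. By Lemma~\ref{lem: fixed rank} the supports are admissible and the objects of each class are bounded. The defining conditions are constructible. Indeed, after stratifying the base of a family, the cohomology sheaves of $E$ and $E^\vee$ are flat and commute with base change, and the proof of Lemma~\ref{lem: dual} expresses $\nu^+(E)$ in terms of $E^\vee$.

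\subsection{Pairs}

\begin{proposition}\label{prop: identities}
For $m\geq0$ we have
\begin{enumerate}
\item $\delta(\CS)*\delta(\CC_{\{\infty\}})=\delta(\CC_{\{\infty\}})*\delta(\CP)$,
\item $\delta(\CC_{(m,\infty)})*\delta(\CL_m)=\delta(\CP)*\delta(\CC_{[-m,\infty)})$,
\item $\delta(\CP)=\delta(\CV)*\delta(\CP^\circ)$,
\item $\delta(\CL_m)=\delta(\CV)*\delta(\CL_m^\circ)$ modulo classes with $d>d_0$, provided that $m\geq m(d_0)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $\delta(\CZ)=\delta(\CZ_1)*\delta(\CZ_2)$ whenever $\Hom(\CZ_1,\CZ_2)=0$ and $\CZ$ is the class of all extensions of an object of $\CZ_2$ by an object of $\CZ_1$.

Both sides of (i) describe the objects with $\nu^-(E)=\infty$. On the left the subobject is $\CH^0(E)$. On the right it is the shift of the $0$-dimensional part of $T(E)$.

Both sides of (ii) describe the objects with $\nu^+(E)<\infty$ and $\nu^-(E)\geq-m$. On the left the subobject is the shift of the part of $T(E)$ with slopes greater than $m$. On the right the quotient is the shift of $\CH^1(E)$ modulo its $0$-dimensional part.

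Identities (iii) and (iv) follow from \eqref{eq: bar} and Lemma~\ref{lem: bar}.
\end{proof}

The elements whose logarithm has all its components in $\mathfrak h$ form a group. It contains $\delta(\CS)$ and $\delta(\CC_I)$, because these are Harder--Narasimhan products of the elements in Theorem~\ref{thm: integration}~(ii). It also contains $\delta(\CV)$. By Proposition~\ref{prop: identities} it contains $\delta(\CP)$, $\delta(\CP^\circ)$ and $\delta(\CL_m)$. Under the assumption of (iv) it contains $\delta(\CL_m^\circ)$ modulo $d>d_0$. The map $\delta\mapsto e^{J(\log\delta)}$ is a group homomorphism.

\begin{definition}\label{def: PT}
The invariants $\PT_{r,\gamma,n}$ are defined by
\[ \PT=J\big(\log\delta(\CP^\circ)\big)=\sum_{r,\gamma,n}\PT_{r,\gamma,n}\,z^{(r,\gamma,n)}. \]
\end{definition}

Non-zero pairs have positive rank, so the logarithm has no effect in rank one. The Euler form vanishes on $\Coh_{\leq1}(X)$. Hence, for $I\subset\mathbb R$ bounded below,
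\begin{equation}\label{eq: N}
N_I:=J\big(\log\delta(\CC_I)\big)=\sum_{n/(H\cdot\beta)\in I}N_{n,\beta}\,q^nt^\beta.
\end{equation}

\section{Boundedness}\label{sec: bounded}

\subsection{Reflexive sheaves}

A stable sheaf whose rank is large compared with its Chern classes has almost as many sections as a trivial bundle. The following statement is proved in Appendix~\ref{appendix}.

\begin{proposition}\label{prop: sections}
Fix $c_0$ and $d_0$. The difference $r(G)-h^0(G)$ is bounded above on the slope stable reflexive sheaves $G$ with $c(G)=c_0$ and $d(G)\leq d_0$. If $c(G)=d(G)=0$, then $G\cong\CO_X$.
\end{proposition}

Together with \ref{B1} this gives:

\begin{corollary}\label{cor: reflexive}
The slope stable reflexive sheaves $G\not\cong\CO_X$ of degree zero with $d(G)\leq d_0$ form a bounded family. They satisfy $d(G)>0$.
\end{corollary}

\subsection{Complexes}

We now extend Proposition~\ref{prop: sections} to $\CA$. The difficulty is that the $1$-dimensional subquotients of an object can have many sections, and each section allows one more copy of $\CO_X$ to be attached. We choose the filtration so that these sections stay under control.

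\begin{lemma}\label{lem: rank}
The difference $r(E)-\dim\Hom(\CO_X,E)$ is bounded above on the objects $E\in\CA$ with $T(E)=0$ and $d(E)\leq d_0$. If $T(E)=0$ and $d(E)=0$, then $E\in\CV$.
\end{lemma}
\begin{proof}
The difference is $r(\overline E)$, and we may assume $\overline E\neq0$. We will find a subobject $G\subset\overline E$, which is a sheaf, such that $T=T(\overline E/G)$ has the following properties:
\begin{enumerate}[label={(\alph*)}]
\item $r(G)$, $h^1(G)$ and $h^0(T)$ are bounded in terms of $d_0$,
\item $d(G)+d(T[-1])>0$.
\end{enumerate}
Granting this, let $E'$ be the quotient of $\overline E/G$ by $T[-1]$. Then $T(E')=0$ and $0\leq d(E')<d(E)$. This proves the second assertion. Since $\Hom(\CO_X,\overline E)=0$, we have
\[ \dim\Hom(\CO_X,E')\leq h^1(G)+h^0(T). \]
By induction on $2d_0$ the rank of $E'$ is bounded, and so is $r(\overline E)=r(G)+r(E')$.

\emph{Case 1: $T(\overline E)\neq0$.} Take $G=0$. By Lemma~\ref{lem: bar} we have $\nu_{\max}(T)\leq m(d_0)$. So $T$ is pure of dimension one, which gives (b), and \ref{B3} gives (a).

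\emph{Case 2: $T(\overline E)=0$.} Then $\CH^0(\overline E)$ is non-zero and reflexive. Let $G\subset\CH^0(\overline E)$ be a saturated stable subsheaf of degree zero. It is reflexive, it has no sections, and it is a subobject of $\overline E$ in $\CA$. By Corollary~\ref{cor: reflexive} it lies in a bounded family and (b) holds. It remains to bound $h^0(T)$.

Dualizing a surjection $\CO_X(-a)^{\oplus b}\to G^*$ gives an exact sequence of sheaves
\[ 0\to G\to\CO_X(a)^{\oplus b}\to G'\to0 \]
with $G'$ torsion-free. We can choose $a$ and $b$ depending only on $d_0$. Then $G'$ and $Q=(G')^{**}/G'$ vary in bounded families.

Let $T'\subset T$ be the part with slopes greater than $m(d_0)+a$, including the $0$-dimensional part. By \ref{B4},
\[ \Ext^2(T',\CO_X(a))=H^1(T'(-a))^*=0. \]
Hence the natural map
\[ \Hom(T',Q)=\Ext^1(T',G')\to\Ext^2(T',G) \]
is surjective. The preimage of $T'[-1]$ in $\overline E$ is an extension of $T'[-1]$ by $G$, and its class comes from some $\phi\colon T'\to Q$. The extension splits over $\ker\phi$. So $(\ker\phi)[-1]$ embeds in $\overline E$, and $T(\overline E)=0$ forces $\phi$ to be injective. Therefore
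\[ h^0(T)\leq h^0(Q)+h^0(T/T'), \]
and the last term is bounded by \ref{B3}.
\end{proof}

\begin{theorem}\label{thm: bounded}
For all $m$ and $d_0$, the objects $E\in\CL_m^\circ$ with $d(E)\leq d_0$ form a bounded family. Every non-zero object of $\CL_m^\circ$ or $\CP^\circ$ has $d(E)>0$.
\end{theorem}
\begin{proof}
The quotient $E'$ of $E$ by $T(E)[-1]$ satisfies $T(E')=0$ and
\[ \dim\Hom(\CO_X,E')\leq h^0(T(E)). \]
The right side is bounded by \ref{B3}. So $r(E)=r(E')$ is bounded by Lemma~\ref{lem: rank}. By Lemma~\ref{lem: fixed rank}, $n(E)$ is bounded below. The same applies to $E^\vee\in\CL_m$, so $n(E)=-n(E^\vee)$ is also bounded above. Lemma~\ref{lem: fixed rank} now gives the first claim.

If $d(E)=0$ and $\nu^+(E)<\infty$, then $T(E)=0$, so $E\in\CV$. This gives the second claim.
\end{proof}

\section{Rationality and functional equation}\label{sec: rationality}

Fix $d_0$ and $m\geq m(d_0)$. In Sections~\ref{subsec: polynomial} and~\ref{subsec: proof} we work modulo classes with $d>d_0$.

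\subsection{Polynomiality}\label{subsec: polynomial}

Conjugation by $e^{\Li_2(x)}$ is the automorphism
\begin{equation}\label{eq: theta}
\theta=\exp\{\Li_2(x),-\},\qquad\theta(z^\alpha)=(1-x)^{\chi(\alpha)}z^\alpha.
\end{equation}
It fixes $x$ and $t^\gamma$, and $\theta^{-1}(q)=u$. The derived dual induces the involution
\[ \sigma\colon\ x\mapsto x,\quad q\mapsto q^{-1},\quad t^\gamma\mapsto t^{\gamma^\vee}, \]
which reverses the bracket. The composition $\rho=\theta^{-1}\sigma$ also reverses the bracket, and it acts by
\[ \rho\colon\ u\leftrightarrow v,\quad t^\gamma\mapsto t^{\gamma^\vee}. \]
Thus $\sigma$ and $\rho$ reverse the order of Baker--Campbell--Hausdorff products.

Let $\mathfrak p$ be the space of finite sums $\sum g_\gamma t^\gamma$ with $g_\gamma\in\BQ[u,v]$ and $0<d(\gamma)\leq d_0$. Since $\{u,v\}=1-uv$, it is a nilpotent Lie algebra. So is the space $\mathfrak p'$ obtained by inverting all $1-u^k$ and $1-v^k$. Laurent expansion at $q=0$ is injective on $\mathfrak p'$ and respects the bracket.

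\begin{proposition}\label{prop: K}
The element $K=J\big(\log\delta(\CL_m^\circ)\big)$ lies in $\mathfrak p$ and is fixed by $\rho$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm: bounded}, $\delta(\CL_m^\circ)-1$ is a finite sum of terms with $d>0$. The same then holds for $K$. Write
\[ K=\sum_{\gamma,n}k_{\gamma,n}(x)\,q^nt^\gamma, \]
a finite sum with $k_{\gamma,n}\in\BQ[x]$.

By Lemma~\ref{lem: dual} the derived dual is an anti-equivalence of $\CL_m$. Exact sequences in $\CL_m$ are triangles, so it reverses filtrations with factors in $\CL_m$. It therefore preserves each power of $\delta(\CL_m)-1$, and hence $\log\delta(\CL_m)$. Being an automorphism of $\CM$, it also preserves the Behrend function. So $L=J(\log\delta(\CL_m))$, which has finitely many terms in each rank, satisfies $\sigma L=L$.

Proposition~\ref{prop: identities}~(iv) gives $e^L=e^{\Li_2(x)}e^K$. Applying $\sigma$ we get $e^L=e^{\sigma K}e^{\Li_2(x)}$. Hence $\sigma K=\theta K$, that is, $\rho K=K$. In coefficients this reads
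\[ k_{\gamma,n}(x)=(1-x)^n\,k_{\gamma^\vee,-n}(x). \]
The coefficient of $t^\gamma$ in $K$ is therefore
\[ \sum_{n\geq0}k_{\gamma,-n}(x)\,v^n+\sum_{n>0}k_{\gamma^\vee,-n}(x)\,u^n. \]
Since $x=1-uv$, this is a polynomial in $u$ and $v$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm: main} and~\ref{thm: GV}}\label{subsec: proof}

Integrating (ii), (iii) and (iv) of Proposition~\ref{prop: identities} gives
\[ e^{N_{(m,\infty)}}\,e^{\Li_2(x)}\,e^K=e^{\Li_2(x)}\,e^{\PT}\,e^{N_{[-m,\infty)}}, \]
and so
\begin{equation}\label{eq: PT}
e^{\PT}=e^{\theta^{-1}N_{(m,\infty)}}\,e^K\,e^{-N_{[-m,\infty)}}.
\end{equation}
Consider the polynomial truncation of $R$,
\[ A(w)=\sum_{\beta>0}\Big(\tfrac12N_{0,\beta}+\sum_{0<n\leq mH\cdot\beta}N_{n,\beta}\,w^n\Big)t^\beta. \]
By \eqref{eq: N} we have $N_{(m,\infty)}=R(q)-A(q)$ and $N_{[-m,\infty)}=R(q)+A(q^{-1})$. Using $R(q)=-R(v)$, we find
\[ \theta^{-1}N_{(m,\infty)}=R(u)-A(u),\qquad-N_{[-m,\infty)}=R(v)-A(v), \]
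where the right sides are elements of $\mathfrak p'$, expanded at $q=0$. The elements $R(u)$ and $A(u)$ Poisson commute, as do $R(v)$ and $A(v)$. So \eqref{eq: PT} becomes
\[ e^{\PT}=e^{R(u)}\,e^C\,e^{R(v)},\qquad\text{where}\quad e^C=e^{-A(u)}\,e^K\,e^{-A(v)}. \]

By Proposition~\ref{prop: K} we have $C\in\mathfrak p$, and hence $\PT\in\mathfrak p'$. In both products, $\rho$ exchanges the two outer exponents and reverses the order of the factors. Since $\rho K=K$, it follows that $\rho C=C$ and $\rho\,\PT=\PT$.

Setting $x=0$ is compatible with the bracket. It sends $\PT$ to zero, and it sends $R(u)$ and $R(v)$ to $R(q)$ and $-R(q)$. Hence it sends $C$ to zero, so each $C_\gamma$ is divisible by $1-uv$. Finally, the equation $e^C=e^{-R(u)}e^{\PT}e^{-R(v)}$ shows that $C$ is unique and does not depend on $m$ or $d_0$. As $d_0$ was arbitrary, both theorems follow.\qed

\subsection{Proof of Corollary~\ref{cor: DT}}

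By Theorem~\ref{thm: integration}~(iii), conjugation by the integral of $\delta(\CC_{\{\infty\}})$ fixes $q$ and $t^\gamma$, and it multiplies $x$ by
\[ \exp\Big(e(X)\sum_{n\geq1}\sum_{k\mid n}\frac{n}{k^2}\,q^n\Big)=M(q)^{e(X)}. \]
The integral of $\delta(\CS)$ is $\prod_pe^{\DT(p)}$. The formula now follows from (i) and (iii) of Proposition~\ref{prop: identities} and Theorem~\ref{thm: GV}.

The coefficient of $z^\alpha$ in the logarithm of the left side is $\DT_\alpha$ plus a polynomial in invariants of smaller rank with $d\leq d(\alpha)$. Hence $C$ and $R$ modulo $d>d_0$, together with $e(X)$, determine all the invariants in question. Modulo $d>d_0$, the series $R$ is determined by finitely many $N_{n,\beta}$, and $C$ has finitely many non-zero coefficients. Solving the formula for $C$ expresses each of them through $e(X)$ and finitely many $\DT_\alpha$ and $N_{n,\beta}$.\qed

\subsection{Finite fundamental group}\label{subsec: pi1}

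Let $X$ be a Calabi--Yau 3-fold with finite fundamental group. Let $V_1,\ldots,V_s$ be the irreducible flat bundles, of ranks $r_1,\ldots,r_s$. Call a pair non-degenerate if it receives no non-zero map from any $V_i$, and put
\[ \varphi(x)=\prod_i(1-x^{r_i})^{r_i},\qquad u=q\,\varphi(x),\qquad v=q^{-1}. \]

\begin{theorem}
The series $\PT_\gamma(q,x)$ is the expansion of an element $f_\gamma$ of $\BQ[x,u,v]$, localized at the $1-u^k$ and $1-v^k$. It satisfies
\[ f_\gamma\Big(\frac1{q\,\varphi(x)},\,x\Big)=f_{\gamma^\vee}(q,x). \]
\end{theorem}
\begin{proof}
We list the changes. Let $\pi\colon\widetilde X\to X$ be the universal cover, and $W=\pi_*\CO_{\widetilde X}=\bigoplus_iV_i^{\oplus r_i}$. The $V_i$ are simple in $\CA$, and $\Ext^1(V_i,V_j)=0$ because $H^1(\CO_{\widetilde X})=0$. Let $\CV$ consist of their direct sums. In \eqref{eq: bar} use the subobject $\bigoplus_i\Hom(V_i,E)\otimes V_i$, which has rank $\dim\Hom(W,E)$. In Lemma~\ref{lem: rank} and Theorem~\ref{thm: bounded}, replace $\Ext^j(\CO_X,-)$ by $\Ext^j(W,-)$. Facts \ref{B3} and \ref{B4} also hold for $F\otimes W^*$, with larger constants.

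Let $G$ be stable, reflexive, of degree zero and not flat. Then $\pi^*G$ is polystable without trivial summands. Corollary~\ref{cor: reflexive} on $\widetilde X$ bounds the number and the ranks of its summands. So that corollary holds on $X$ for such $G$.

Finally, $V_i$ has numerical class $r_i[\CO_X]$. Hence $J(\log\delta(\CV))=\sum_i\Li_2(x^{r_i})$ and $\theta^{-1}(q)=q\,\varphi(x)$. The ring $\BQ[x,u,v]$ is closed under the bracket, because $\{x,u\}=xu$, $\{x,v\}=-xv$ and $\{u,v\}=-x\varphi'(x)$. Sections~\ref{subsec: polynomial} and~\ref{subsec: proof} now apply with this ring in place of $\BQ[u,v]$.
\end{proof}

\section{Sheaves of minimal degree}\label{sec: minimal}

Let $D$ and $\alpha$ be as in Theorem~\ref{thm: sum}. By minimality of the degree, a sheaf $E$ with $\ch_1(E)=D$ is semistable if and only if it is stable. This happens exactly when
\begin{equation}\label{eq: stable}\tag{$*$}
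\begin{gathered}
\text{$E$ has no non-zero subsheaf of dimension at most one, and}\\
\text{no non-zero torsion-free quotient of degree at most zero.}
\end{gathered}
\end{equation}
In positive rank, \eqref{eq: stable} is also equivalent to slope stability.

\subsection{Reflections}

The next lemma is the 3-fold version of an argument from~\cite{Ma01,Yo99}.

\begin{lemma}\label{lem: reflection}
Let $E$ be a stable sheaf with $\ch_1(E)=D$.
\begin{enumerate}
\item If $r(E)>0$, then every non-zero section $\CO_X\to E$ is injective with stable cokernel.
\item If $r(E)=0$ and $d(E)>\frac12H\cdot D^2$, then $H^0(E)=0$.
\item Every non-split extension $0\to\CO_X\to E'\to E\to0$ is stable.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The cokernel satisfies \eqref{eq: stable}, because $\Ext^1(F,\CO_X)=0$ for $F\in\Coh_{\leq1}(X)$.

(ii) The image of a non-zero section is the structure sheaf of a divisor of class $D$. Its cokernel has dimension at most one, so $d(E)\leq\frac12H\cdot D^2$.

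(iii) If \eqref{eq: stable} fails, then $E'$ has a slope stable torsion-free quotient $G$ of degree at most zero. As $\Hom(E,G)=0$, the map $\CO_X\to G$ is non-zero. It is then an isomorphism, and the extension splits.
\end{proof}

Let $\CS_\alpha$ be the class of stable sheaves of class $\alpha+r[\CO_X]$, for all $r\geq0$.

\begin{lemma}\label{lem: minimal bounded}
The family $\CS_\alpha^\circ$ is bounded.
\end{lemma}
\begin{proof}
It suffices to bound the rank $r$ of $E\in\CS_\alpha^\circ$. By Proposition~\ref{prop: sections} there is $r_0\geq1$, depending only on $\alpha$, with $h^0(E^{**})\geq r-r_0$. Suppose $k=r-r_0$ is positive. Applying Lemma~\ref{lem: reflection}~(i) repeatedly, we find $\CO_X^{\oplus k}\subset E^{**}$ with stable quotient of rank $r_0$.

Let $E_1$ and $Q$ be the kernel and the image of $\CO_X^{\oplus k}\to E^{**}/E$. Since $E_1\subset E$ has no sections, $k\leq h^0(Q)$. The sheaf $E/E_1$ is a subsheaf of $E^{**}/\CO_X^{\oplus k}$ which agrees with it in codimension one, so it is stable of rank $r_0$. Its class is $\alpha+r_0[\CO_X]+[Q]$. By Bogomolov's inequality and \ref{B1}, the multiplicity and the Euler characteristic of $Q$ are bounded above.

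The sheaf $Q$ is globally generated. So a $1$-dimensional semistable quotient of $Q$ contains the structure sheaf $\CO_Z$ of a curve of bounded multiplicity. By \ref{B1}, $\chi(\CO_Z)=-\chi(I_Z)$ is bounded below. Hence $\nu_{\min}(Q)$ is bounded below. By \ref{B2}, $h^0(Q)$ is bounded, and so is $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: sum}}

Let $\CQ$ be the class of sheaves $E$ which fit in an exact sequence
\[ 0\to E_0\to E\to\CO_X^{\oplus a}\to0,\qquad E_0\in\CS_\alpha,\quad a\geq0. \]
A non-zero section of $E$ either maps non-trivially to $\CO_X^{\oplus a}$ or lies in $E_0$. In both cases it is injective with cokernel in $\CQ$, by (i) and (ii) of Lemma~\ref{lem: reflection}. Conversely, an extension of $E$ by $\CO_X$ lies in $\CQ$. This follows from Lemma~\ref{lem: reflection}~(iii) if its restriction to $E_0$ does not split, and from $\Ext^1(\CO_X,\CO_X)=0$ if it does. Hence
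\[ \delta(\CS_\alpha)*\delta(\CV)=\delta(\CQ)=\delta(\CV)*\delta(\CQ^\circ) \]
in the Hall algebra completed by the rank.

By \eqref{eq: theta}, the integral of $\delta(\CQ^\circ)=\delta(\CV)^{-1}*\delta(\CS_\alpha)*\delta(\CV)$ is
\[ (1-x)^{-\chi}\sum_{r\geq0}(-1)^{r\chi}\,\DT_{\alpha+r[\CO_X]}\,x^r\,z^\alpha. \]
If $E\in\CQ^\circ$, then $E_0\in\CS_\alpha^\circ$ and $a\leq h^1(E_0)$. By Lemma~\ref{lem: minimal bounded} the rank of $E$ is bounded. So the displayed series is a polynomial in $x$. Therefore the sum over $r$ is a polynomial which vanishes to order at least $\chi$ at $x=1$. This is the assertion.\qed

\appendix

\section{Sections of stable sheaves of large rank}\label{appendix}

We deduce Proposition~\ref{prop: sections} from a statement about surfaces. Let $S$ be a compact simply connected K\"ahler surface. We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$ which depends only on $S$, and in particular not on the rank of any bundle. For linear maps, $|\cdot|$ is the Hilbert--Schmidt norm. For sections, $\|\cdot\|$ is the $L^2$-norm, and the Sobolev space $W^{1,2}$ has squared norm $\|s\|^2+\|\nabla s\|^2$.

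\begin{proposition}\label{prop: split}
Let $V$ be a Hermitian holomorphic bundle of rank $r$ on $S$, with Chern curvature $F$ and energy $\CE=\int_S|F|^2$. Then $V\cong\CO_S^{\oplus k}\oplus V'$ with $\rk V'\lesssim\CE$.
\end{proposition}

\subsection{An approximate frame}

\begin{lemma}\label{lem: frame}
There is a smooth bundle map $\Psi\colon S\times\BC^r\to V$, of pointwise operator norm at most $1$, such that
\[ \int_S|\nabla\Psi|^2+|\Psi^*\Psi-1|^2\lesssim\CE. \]
\end{lemma}
\begin{proof}
Fix a point $o\in S$. Choose finitely many geodesically convex balls $U_i\Subset U_i'$ such that the $U_i$ cover $S$. For $y\in U_i'$ choose a path $p_i(y,\cdot)$ from $o$ to $y$, smoothly in $y$. The non-empty intersections $U_i'\cap U_j'$ are contractible and $S$ is simply connected. So we can also choose homotopies $h_{ij}(y,\cdot,\cdot)$ with fixed endpoints from $p_i(y,\cdot)$ to $p_j(y,\cdot)$, smoothly in $y\in U_i'\cap U_j'$.

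Let $\Psi_i(y)$ be the parallel transport along $p_i(y,\cdot)$ of a unitary frame at $o$. The variation of parallel transport in a family of paths is an integral of the curvature, composed with unitary maps. Hence, on $U_i$ and on $U_i\cap U_j$ respectively,
\[ |\nabla\Psi_i|^2(y)\lesssim\int_{[0,1]}|F|^2\circ p_i(y,\cdot),\qquad|\Psi_i-\Psi_j|^2(y)\lesssim\int_{[0,1]^2}|F|^2\circ h_{ij}(y,\cdot,\cdot). \]
Glue the $\Psi_i$ with a partition of unity. The resulting $\Psi$ has operator norm at most $1$ and satisfies
\[ \int_S|\nabla\Psi|^2+|\Psi^*\Psi-1|^2\leq\int_S|F|^2\,d\lambda \]
for a finite measure $\lambda$. This holds for every unitary connection, and $\lambda$ does not depend on the bundle.

The measure $\lambda$ may be singular, so we average. Composing the flows of finitely many vector fields gives diffeomorphisms $\phi_w$ of $S$, indexed by a closed Euclidean ball $B$, such that $w\mapsto\phi_w(y)$ is a submersion for every $y$. Then
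\[ \int_B\int_S|F|^2(\phi_w(y))\,d\lambda(y)\,dw\lesssim\CE. \]
Choose $w$ for which the inner integral is $\lesssim\CE$. Apply the construction to $\phi_w^*V$ and transport the result back. The derivatives of $\phi_w^{\pm1}$ are uniformly bounded, so the estimate follows.
\end{proof}

\subsection{Small eigenvalues}

The next lemma is Rumin's inequality in matrix form. The proof follows~\cite{Fr14,Ru10}.

\begin{lemma}\label{lem: Rumin}
Let $E$ be a Hermitian bundle on $S$ with a unitary connection. Let $a\colon\BC^N\to W^{1,2}(E)$ be a linear map of operator norm at most $1$, viewed as a bundle map. Then $\int_S|aa^*|^2\lesssim N$.
\end{lemma}
\begin{proof}
Let $\Delta=\nabla^*\nabla+1$, and let $\Pi_\lambda$ be its spectral projection on $[0,\lambda]$. The heat kernel of $\nabla^*\nabla$ is bounded in operator norm by the scalar heat kernel~\cite{HSU80}. Taking time $1/\lambda$ gives $\Pi_\lambda(y,y)\lesssim\lambda^2$ in operator norm. Summing over dyadic intervals, we get $(\Delta^{-1}\Pi_\lambda)(y,y)\leq\kappa\lambda$ with $\kappa$ depending only on $S$.

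For a unit vector $e\in E_y$, the functional $s\mapsto\langle(\Pi_\lambda s)(y),e\rangle$ on $W^{1,2}$ thus has norm at most $\sqrt{\kappa\lambda}$. So $|(\Pi_\lambda a)(y)^*e|\leq\sqrt{\kappa\lambda}$. Apply this to an orthonormal eigenbasis of $a(y)a(y)^*$, with eigenvalues $\varrho_j$. We obtain
\[ \big|((1-\Pi_\lambda)a)(y)\big|^2\geq\sum_j\big(\sqrt{\varrho_j}-\sqrt{\kappa\lambda}\big)_+^2. \]
Integrate over $\lambda>0$ and $y\in S$. The left side gives the sum of the squared $W^{1,2}$-norms of the columns of $a$, which is at most $N$. The right side gives $\frac1{6\kappa}\int_S|aa^*|^2$.
\end{proof}

\begin{lemma}\label{lem: small}
There is $\varepsilon>0$, depending only on $S$, such that the Dolbeault Laplacian on $V$-valued $(0,1)$-forms has $N\lesssim\CE$ eigenvalues in $[0,\varepsilon]$, counted with multiplicity.
\end{lemma}
\begin{proof}
Let $\CD=\bar\partial+\bar\partial^*$ and $\varepsilon\leq1$. Choose a $W^{1,2}$-orthonormal basis $a_1,\ldots,a_N$ of the sum of these eigenspaces. Let $a$ be the corresponding bundle map, and $M=\sum_i\|a_i\|^2$. We have $\|\CD a_i\|^2\leq\varepsilon\|a_i\|^2$. The Weitzenb\"ock formula and Lemma~\ref{lem: Rumin} give
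\begin{equation}\label{eq: Weitz}
N\lesssim M+\int_S|F|\,|aa^*|\lesssim M+\sqrt{\CE N}.
\end{equation}
Since $|\Psi\Psi^*-1|=|\Psi^*\Psi-1|$, Lemmas~\ref{lem: frame} and~\ref{lem: Rumin} give
\begin{equation}\label{eq: M}
M-\sum_i\|\Psi^*a_i\|^2=\int_S\tr\big((1-\Psi\Psi^*)aa^*\big)\lesssim\sqrt{\CE N}.
\end{equation}

As $H^{0,1}(S)=0$, the operator $\CD\colon W^{1,2}(\Lambda^{0,0}\oplus\Lambda^{0,2})\to L^2(\Lambda^{0,1})$ on the trivial line bundle has a bounded right inverse. Tensoring with $\BC^r$ does not change its norm. Applying it to $\Psi^*a_i$, we obtain $\BC^r$-valued forms $b_i$ with
\[ \CD b_i=\Psi^*a_i,\qquad\|b_i\|\lesssim\|a_i\|. \]
The map $b\colon\BC^N\to W^{1,2}$ has operator norm $\lesssim1$, so $\int_S|bb^*|^2\lesssim N$.

The Leibniz rule reads $\CD(\Psi b_i)=\Psi\CD b_i+Zb_i$, for a bundle map $Z$ with $|Z|\lesssim|\nabla\Psi|$. Therefore
\[ \sum_i\|\Psi^*a_i\|^2=\sum_i\langle\Psi b_i,\CD a_i\rangle-\int_S\tr(Zba^*). \]
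We have $|ba^*|^2\leq|aa^*|\,|bb^*|$. So the right side is $\lesssim\sqrt\varepsilon\,M+\sqrt{\CE N}$ by the Cauchy--Schwarz inequality. For small $\varepsilon$, this and \eqref{eq: M} give $M\lesssim\sqrt{\CE N}$. Now \eqref{eq: Weitz} gives $N\lesssim\CE$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop: split}}

View $\Psi$ as a linear map $\BC^r\to L^2(V)$. It has operator norm $\lesssim1$. Decompose it according to the spectrum of $\bar\partial^*\bar\partial$.

The part in $(\varepsilon,\infty)$ has squared Hilbert--Schmidt norm at most $\varepsilon^{-1}\int_S|\bar\partial\Psi|^2\lesssim\CE$. The operator $\bar\partial$ embeds each eigenspace with positive eigenvalue into the corresponding eigenspace of $(0,1)$-forms. By Lemma~\ref{lem: small}, the part in $(0,\varepsilon]$ has rank $\lesssim\CE$, and hence squared Hilbert--Schmidt norm $\lesssim\CE$. What remains is a holomorphic map $s\colon\CO_S^{\oplus r}\to V$ with $\int_S|s-\Psi|^2\lesssim\CE$.

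The same argument applies to $V^*$ and the transpose of $\Psi^*$. It gives a holomorphic map $s'\colon V\to\CO_S^{\oplus r}$ with $\int_S|s'-\Psi^*|^2\lesssim\CE$.

Choose a point at which $s-\Psi$, $s'-\Psi^*$ and $\Psi^*\Psi-1$ all have squared norm $\lesssim\CE$. Each of them has $\lesssim\CE$ singular values greater than $\frac14$. So at this point $s's-1$ is the sum of a matrix of rank $\lesssim\CE$ and a matrix of operator norm at most $\frac34+\frac1{16}<1$. Hence the rank $k$ of $s's$ satisfies $r-k\lesssim\CE$. The matrix $s's$ is holomorphic, hence constant. It follows that $\CO_S^{\oplus k}$ is a direct summand of $V$.\qed

\subsection{Proof of Proposition~\ref{prop: sections}}

We may replace $H$ by a very ample multiple. Let $\omega$ be the Fubini--Study form in the class $H$. Crofton's formula states that
\[ \int_X\eta\wedge\omega=\int_{S\in|H|}\Big(\int_S\eta\Big)\,dS \]
for every integrable $4$-form $\eta$.

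A stable reflexive sheaf $G$ is locally free outside a finite set. By Bando--Siu~\cite[Theorem 3]{BS94} it carries there a Hermitian--Einstein metric with square integrable curvature $F$. Pointwise, $\tr(F\wedge F)\wedge\omega$ is a fixed positive multiple of $(|F|^2-|\Lambda F|^2)\,\omega^3$. For general $S$ we have $\int_S\tr(F\wedge F)=8\pi^2d(G)$. Hence
\begin{equation}\label{eq: energy}
\int_X|F|^2\,\omega^3=\kappa_1\,d(G)+\kappa_2\,\frac{c(G)^2}{r(G)},
\end{equation}
with positive constants depending only on $(X,H)$. If $c(G)=d(G)=0$, then $G$ is flat on the complement of a finite set. This complement is simply connected, so $G\cong\CO_X$.

Suppose that $G_i$ is a sequence as in the proposition with $r(G_i)-h^0(G_i)\to\infty$. By \eqref{eq: energy} the energies are bounded, and $d(G_i)$ takes finitely many values. Apply Crofton's formula to $|F_i|^2\omega^2$ and use Fatou's lemma. We find a smooth $S\in|H|$ which avoids the singular points of all $G_i$, and a subsequence along which $\int_S|F_i|^2$ is bounded.

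The surface $S$ is simply connected by the Lefschetz theorem. By Proposition~\ref{prop: split},
\[ G_i|_S\cong\CO_S^{\oplus k_i}\oplus V_i \]
with $V_i$ of bounded rank. By the Chern--Weil formula, a subsheaf of $G_i|_S$ of rank $\ell$ has degree $\lesssim\sqrt\ell\int_S|F_i|$. So the maximal slopes of the $V_i$ are bounded above. Since $K_S=H|_S$, the Hilbert polynomial of $V_i$ is determined by its rank, $c(G_i)$ and $d(G_i)$. By~\cite[Theorem 3.3.7]{HL10}, the $V_i$ form a bounded family of vector bundles.

We have $H^1(\CO_S(-j))=0$ for $j\geq1$. By Serre duality and Serre vanishing, the sum
\[ \sum_{j\geq1}h^1\big(G_i|_S(-j)\big)=\sum_{j\geq1}h^1\big(V_i^*(j+1)\big) \]
is therefore at most a constant $B$, independent of $i$. As $G_i$ is reflexive, $H^1(G_i(-j))=0$ for $j\gg0$. The sequences
\[ 0\to G_i(-j-1)\to G_i(-j)\to G_i|_S(-j)\to0 \]
now give $h^1(G_i(-1))\leq B$, and then $h^0(G_i)\geq k_i-B$. Since $r(G_i)-k_i$ is bounded, this contradicts the choice of the sequence.\qed

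\end{document}
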